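\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\HR}{\mathbb H^2\times\mathbb R}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Symmetry of stable CMC surfaces]{Symmetry of stable constant mean curvature surfaces in $\mathbb H^2\times\mathbb R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed immersed surface of constant mean curvature (CMC) $H$ in $\HR$. We prove that if $\Sigma$ has Morse index one, then it is an embedded rotational sphere. This settles the conjecture of Nelli and Rosenberg on closed weakly stable CMC surfaces in $\HR$, which was known for $H\ge 1/\sqrt2$. The proof uses test functions related to the Jacobi fields of infinitesimal isometries, a weighted form of Hersch's balancing argument, and a sharp Willmore-type inequality.
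\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Closed CMC surfaces are the critical points of area among surfaces enclosing a fixed volume. Barbosa and do Carmo \cite{BdC} proved that the stable ones in $\R^3$ are round spheres, and Barbosa, do Carmo and Eschenburg \cite{BdCE} obtained the same conclusion in all simply connected space forms. For spaces with fewer isometries, a basic question is

\begin{problem}\label{P1}
Must a closed stable CMC surface in a homogeneous $3$-manifold inherit the rotational symmetry of the ambient space?
\end{problem}

We consider $\HR$, where $\Hy$ has curvature $-1$. Closed CMC surfaces exist there only for $H>1/2$, and for each such $H$ there is an embedded rotational sphere $S_H$. Hsiang and Hsiang \cite{HH} showed that these spheres solve the isoperimetric problem and are the only closed embedded CMC surfaces. Abresch and Rosenberg \cite{AR} showed that they are the only immersed CMC spheres.

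Nelli and Rosenberg \cite{NR} conjectured that they are also the only closed immersed weakly stable CMC surfaces; see the list of open problems in \cite{FM10}. They proved that the genus of such a surface is at most three when $H>1/\sqrt2$. Souam \cite{So} proved the conjecture for $H\ge1/\sqrt2$. He also bounded the genus by one for $1/\sqrt3<H<1/\sqrt2$ and by two for $H=1/\sqrt3$. To our knowledge, no bound on the genus was available for $1/2<H<1/\sqrt3$. Problem \ref{P1} has been answered in $\mathbb S^2\times\R$ by Souam \cite{So}, in some Berger spheres by Torralbo and Urbano \cite{TU}, and recently in the Heisenberg space by Espinar and Mira \cite{EM}.

Ma, Qian, Wu and Zhang \cite{MQWZ} detect invariance under a rotation through the normal component $\Phi$ of its Killing field. This function solves the Jacobi equation, and it vanishes because its Cauchy data on the boundary do. A closed surface provides neither Cauchy data nor an axis. In our setting, the Wronskians of the horizontal Jacobi fields of this kind with the vertical one have an explicit potential $M$, which takes values in the Minkowski space $\R^{2,1}$. A center of mass of $M$ selects an axis, and stability then forces the Jacobi field $\Phi$ of that axis to vanish.

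We first fix the notion of stability.

\begin{definition}\label{defStable}
Let $\Sigma$ be a closed CMC surface with unit normal $N$ and shape operator $A$. Its Jacobi operator and index form are
\[
L=\Delta+|A|^2+\mathrm{Ric}(N,N),\qquad Q(f)=-\int_\Sigma fLf .
\]
The \emph{Morse index} of $\Sigma$ is the largest dimension of a space of functions on which $Q$ is negative definite. We call $\Sigma$ \emph{weakly stable} if $Q(f)\ge0$ whenever $\int_\Sigma f=0$.
\end{definition}

All surfaces below are smooth, connected and oriented. Our main result is

\begin{theorem}\label{main}
Let $X:\Sigma\to\HR$ be a CMC immersion of a closed surface. If the Morse index of $\Sigma$ is at most one, then $X$ is an embedding and its image is congruent to a rotational sphere $S_H$.
\end{theorem}

\begin{remark}
Nothing is assumed about the value of $H$, the genus or embeddedness. The proof treats all genera at once and does not use the classification theorems quoted above.
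\end{remark}

Every two-dimensional space of functions contains a non-zero function of mean zero, so a weakly stable surface has index at most one. Conversely, $S_H$ is weakly stable \cite{HH,So}. Thus the conjecture of Nelli and Rosenberg holds:

\begin{corollary}
A closed immersed CMC surface in $\HR$ is weakly stable if and only if it is an embedded rotational sphere.
\end{corollary}

One step of the proof involves no stability and is of independent interest.

\begin{theorem}\label{Willmore}
Let $H>1/2$, and let $\Sigma$ be a closed immersed surface in $\HR$ whose mean curvature is at most $H$ in absolute value. Let $\nu$ be the vertical component of its unit normal. Then
\[
\int_\Sigma \nu^2\Big(H-\frac{1-\nu^2}{4H}\Big)^2\ \ge\ \frac{4\pi}{3},
\]
and equality holds for $S_H$.
\end{theorem}

\begin{remark}
Several classical ideas enter the proof. Balancing coordinate functions in hyperbolic space goes back to Heintze \cite{He} and is used in \cite{BdCE}. Balanced meromorphic maps come from Hersch \cite{Hersch} and Yang and Yau \cite{YY}, and were applied to stable CMC surfaces in \cite{RR,So}. For $H=1/2$, the map $M/\nu$ is the hyperbolic Gauss map of Fern\'andez and Mira \cite{FM07}. The level set argument for Theorem \ref{Willmore} is in the spirit of Talenti \cite{Ta} and of L\'opez and Montiel \cite{LM}.
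\end{remark}

Section \ref{sec2} collects the structure equations, and Section \ref{sec3} describes the spheres $S_H$. In Section \ref{sec4} we introduce the potential $M$ and derive the identities it satisfies. Theorem \ref{Willmore} is proved in Section \ref{sec5} and Theorem \ref{main} in Section \ref{sec6}. Section \ref{sec7} discusses what survives in the quotients $\Hy\times\mathbb S^1$. Two standard analytic tools are recalled in Appendix \ref{secA}.

\section{Preliminaries}\label{sec2}

\subsection{Structure equations}
We regard $\Hy$ as the future sheet of the hyperboloid $\langle y,y\rangle=-1$ in $\R^{2,1}$. Write the immersion and its unit normal as
\[
X=(x,z),\qquad N=(n,\nu),\qquad n\in T_x\Hy\subset\R^{2,1}.
\]
Let $A=-\bar\nabla N$, with constant trace $2H$, and let $K$ be the Gauss curvature. Put
\[
T=\nabla z,\qquad s=|T|^2=\langle n,n\rangle=1-\nu^2 .
\]
We identify symmetric tensors with endomorphisms. Since $\partial_z$ is parallel, its derivative together with the Codazzi and Gauss equations gives (cf. \cite{Da})
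\begin{equation}\label{str}
\nabla T=\nu A,\qquad \nabla\nu=-AT,\qquad \dv A=-\nu T,\qquad K=\det A-\nu^2 .
\end{equation}
Moreover $L=\Delta+|A|^2-s$.

Fix $a\in\R^{2,1}$. For a map $w:\Sigma\to\R^{2,1}$ write $w_a=\langle w,a\rangle$, and set $b=\nabla x_a$. The field $b$ is the tangential part of the horizontal vector $a+x_ax$, and the horizontal part of $T$ is $-\nu n$. Hence
\begin{equation}\label{b}
\langle b,T\rangle=-\nu n_a,\qquad |b|^2=x_a^2+\langle a,a\rangle-n_a^2 .
\end{equation}
The Gauss and Weingarten formulas of $\Hy\subset\R^{2,1}$ and of $\Sigma$ give
\begin{equation}\label{hess}
\nabla^2x_a=x_a(I-T\otimes T)+n_aA,\qquad \nabla n_a=-Ab-\nu x_aT .
\end{equation}
Taking a trace and a divergence, and using \eqref{str} and \eqref{b}, we get
\begin{equation}\label{lap}
\begin{aligned}
\Delta x&=(1+\nu^2)x+2Hn,\\
\Delta n&=-|A|^2n-2H(1+\nu^2)x+2A(T,T)x .
\end{aligned}
\end{equation}
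When a point $o\in\Hy$ has been chosen, we write $w_0=-\langle w,o\rangle$, which is the case $a=-o$. In particular $x_0=\cosh\dist(x,o)$.

\begin{lemma}\label{half}
If $\Sigma$ is closed, then $|H|>1/2$.
\end{lemma}
\begin{proof}
Choose any $o$. At a maximum point of $x_0$ we have $x_0>1$ and $b=0$, so $n_0^2=x_0^2-1$ and $\nu=0$ by \eqref{b}. Then $0\ge\Delta x_0=x_0+2Hn_0$, which gives $2|H|\ge x_0/\sqrt{x_0^2-1}>1$.
\end{proof}

From now on $N$ is chosen so that $H>1/2$, and we set
\[
\lambda=\frac1{2H}\in(0,1),\qquad \rho(t)=1-\lambda^2(1-t^2),\qquad \alpha(t)=H^2\rho(t)^2 .
\]
On $\Sigma$ the functions $\rho$ and $\alpha$ are evaluated at $t=\nu$. Thus $\rho=1-\lambda^2s>0$.

\subsection{The Abresch--Rosenberg tensor}
The quadratic differential of \cite{AR} corresponds to the traceless tensor
\[
B=A-H(1+\lambda^2s)I+\lambda\,T\otimes T .
\]
By \eqref{str}, $\dv\big(T\otimes T-\frac s2I\big)=2H\nu T$, and so $\dv B=0$. Put
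\[
\beta=\tfrac12|B|^2,\qquad \omega=B(T,T).
\]
Then $B^2=\beta I$. Expressing $A$ through $B$ gives
\begin{equation}\label{AB}
\begin{gathered}
\nabla\nu=-AT=-H\rho T-BT,\qquad \langle A,B\rangle=2\beta-\lambda\omega,\\
|A|^2-s=2\alpha+2\beta-2\lambda\omega .
\end{gathered}
\end{equation}
Consequently
\begin{equation}\label{divs}
\begin{gathered}
\nabla\rho=-\lambda\rho\nu T-2\lambda^2\nu BT,\qquad \dv(BT)=\nu(2\beta-\lambda\omega),\\
\lambda\dv(\nu T)=\nu^2-\tfrac12s\rho-\lambda\omega .
\end{gathered}
\end{equation}

\begin{proposition}\label{GB}
If $\Sigma$ is closed of genus $g$, then
\[
\int_\Sigma(\alpha-\beta)=4\pi(1-g),\qquad \int_\Sigma(3\nu^2-1)(\alpha-\beta)=0 .
\]
\end{proposition}
\begin{proof}
We have $\det A=2H^2-\frac12|A|^2$ and $2\alpha=2H^2-\frac12s(1+\rho)$. With \eqref{str}, \eqref{AB} and \eqref{divs}, this gives
\[
K+\lambda\dv(\nu T)=\alpha-\beta .
\]
The first identity follows from the Gauss--Bonnet theorem.

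Let $E=H\rho T-BT$. By \eqref{AB} and \eqref{divs}, $\dv E=2\nu(\alpha-\beta)$ and $\langle\nabla\nu,E\rangle=-s(\alpha-\beta)$. Hence $\dv(\nu E)=(3\nu^2-1)(\alpha-\beta)$, which proves the second identity.
\end{proof}

\subsection{Infinitesimal actions}
The normal component of a Killing field lies in the kernel of $L$. Vertical translations give the Jacobi field $\nu$. The Killing fields of $\Hy$ are the Lorentzian cross products $y\mapsto a\times y$ with $a\in\R^{2,1}$, and they give the Jacobi fields
\[
\Phi_a=\det(a,x,n).
\]
For $o\in\Hy$, the function $\Phi_o$ comes from the rotations about the axis $\{o\}\times\R$. As in \cite{MQWZ}, the surface is invariant under these rotations exactly when $\Phi_o\equiv0$.

\section{The rotational spheres}\label{sec3}

Fix $o\in\Hy$ and let $r=\dist(\cdot,o)$. The sphere $S_H$ is the surface of revolution with profile
\begin{equation}\label{SH}
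\tanh\frac r2=\lambda\sqrt{1-t^2},\qquad z=-h(t),\qquad h(t)=\int_0^t\frac{d\tau}{H\rho(\tau)},
\end{equation}
where $-1\le t\le1$. In the Poincar\'e disk centered at $o$, it is the image of the unit sphere of $\R^2\times\R$ under $(v,t)\mapsto(\lambda v,-h(t))$. So it is smooth and embedded.

Along the profile $dz/dr=\sqrt{1-t^2}/t$, so the inward normal has $\nu=t$. The first equation in \eqref{SH} can be written as $\sqrt s\,\sinh r=2H(\cosh r-1)$, which is the integrated form of the CMC equation. Finally, the zone between $t$ and $t+dt$ has area $2\pi\,dt/\alpha(t)$. Hence
\begin{equation}\label{SHarea}
\int_{S_H}F(\nu)\,\alpha=2\pi\int_{-1}^1F(t)\,dt
\end{equation}
for every continuous function $F$.

\section{A potential for the Jacobi fields}\label{sec4}

\begin{definition}
For a CMC surface with $H>1/2$, define $M,c:\Sigma\to\R^{2,1}$ by
\[
M=x+\lambda n,\qquad c=\frac{2M}{\rho}-x=\frac{(1+\lambda^2s)x+2\lambda n}{\rho}.
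\]
We call $c$ the \emph{center map}.
\end{definition}

Direct computation gives
\begin{equation}\label{inner}
\begin{gathered}
\langle M,M\rangle=-\rho,\qquad \langle M,x\rangle=\langle M,c\rangle=\langle c,c\rangle=-1,\\
\langle c,x\rangle=-\frac{1+\lambda^2s}{\rho}.
\end{gathered}
\end{equation}
So $M$ is future timelike and $c$ takes values in $\Hy$. On $S_H$ one has $c\equiv o$.

By \eqref{hess}, \eqref{b} and the definition of $B$,
\begin{equation}\label{gradM}
\nabla M_a=b-\lambda Ab-\lambda\nu x_aT=\frac\rho2\,b-\lambda\nu M_aT-\lambda Bb .
\end{equation}

\begin{remark}
This is how $M$ relates to the Jacobi fields. Let $J$ be the rotation by a right angle in $T\Sigma$, oriented so that $\Phi_a=-\langle b,JT\rangle$. Then
\[
\nabla\Phi_a=-x_aJT-n_aAJT+\nu AJb,\qquad sJb=-\nu n_aJT+\Phi_aT .
\]
Since $AJ=J(2HI-A)$, we obtain
\[
\nu\nabla\Phi_a-\Phi_a\nabla\nu=AJb-\nu x_aJT=2H\,J\nabla M_a .
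\]
\end{remark}

\begin{proposition}\label{LM}
The potential satisfies $LM=2\alpha c+2\beta x$. Moreover, for every $o\in\Hy$,
\begin{equation}\label{key}
M_0\,LM_0\ \ge\ (\alpha+\beta)(1+M_0^2)+\tfrac12|\nabla M_0|^2 .
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{lap}, $\Delta M=(2H-\lambda|A|^2)n+2\lambda A(T,T)x$. Using \eqref{AB}, we find
\begin{align*}
LM&=(2H-\lambda s)\,n+\big(|A|^2-s+2\lambda A(T,T)\big)x\\
&=2H\rho\,n+(2\alpha+s\rho+2\beta)\,x=2\alpha c+2\beta x .
\end{align*}

Now take $a=-o$. By \eqref{gradM}, $\nabla M_0=Y_1+Y_2$, where
\[
Y_1=\frac\rho2\,b-\lambda\nu M_0T,\qquad Y_2=-\lambda Bb .
\]
Put $G(t)=2M_0t-M_0^2-\lambda^2-(1-\lambda^2)t^2$. Since $\lambda n_0=M_0-x_0$, formula \eqref{b} gives $\lambda^2|b|^2=G(x_0)$. Hence $|Y_2|^2=\beta\,G(x_0)$, and
\begin{align*}
4\lambda^2|Y_1|^2&=\rho^2G(x_0)+4\lambda^2\nu^2M_0\big(\rho(M_0-x_0)+\lambda^2sM_0\big)\\
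&=\rho^2G(x_0)+4\lambda^2\nu^2M_0(M_0-\rho x_0).
\end{align*}
On the other hand, $c_0+x_0=2M_0/\rho$ and $c_0-x_0=2(M_0-\rho x_0)/\rho$. Therefore
\begin{align*}
\rho^2\big(G(c_0)-G(x_0)\big)&=\rho^2(c_0-x_0)\big(2M_0-(1-\lambda^2)(c_0+x_0)\big)\\
&=4\lambda^2\nu^2M_0(M_0-\rho x_0).
\end{align*}
As $\alpha=\rho^2/(4\lambda^2)$, this shows that $|Y_1|^2=\alpha\,G(c_0)$.

We have $c_0\ge1$ and $x_0\ge1$, and $G(t)\le2M_0t-M_0^2-1$ for $t\ge1$. Thus
\[
\tfrac12|\nabla M_0|^2\le|Y_1|^2+|Y_2|^2\le M_0(2\alpha c_0+2\beta x_0)-(\alpha+\beta)(1+M_0^2),
\]
which is \eqref{key}.
\end{proof}

We also need a Minkowski-type formula.

\begin{proposition}\label{Mink}
Let $\Sigma$ be closed and put $F=\lambda^2(3\nu^2-1)$. Then
\[
\int_\Sigma\alpha\big((1+F)c-M\big)+\beta\big((1+F)x-M\big)=0 .
\]
\end{proposition}
\begin{proof}
Fix $a\in\R^{2,1}$. In this proof $x,n,c,M$ stand for $x_a,n_a,c_a,M_a$. Let
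\[
V=\rho x-M=M-\rho c .
\]
By \eqref{divs} and \eqref{gradM},
\[
\nabla V=\frac\rho2\,b-\lambda\nu VT+\lambda Bb-2\lambda^2\nu x\,BT .
\]
We reverse the sign of the terms containing $B$ and consider the vector field
\[
Z=\frac\rho2\,b-\lambda\nu VT-\lambda Bb+2\lambda^2\nu x\,BT .
\]
From \eqref{b}--\eqref{divs} and $\dv B=0$, its four terms have divergences
\begin{align*}
\dv\Big(\frac\rho2\,b\Big)&=\frac\rho2\big((1+\nu^2)x+2Hn+\lambda\nu^2n\big)-\lambda^2\nu B(T,b),\\
\dv(-\lambda\nu VT)&=\frac\rho2\big((1-3\nu^2)V+\lambda\nu^2n\big)+\lambda(V+2\lambda^2\nu^2x)\,\omega-\lambda^2\nu B(T,b),\\
\dv(-\lambda Bb)&=\lambda M\omega-2\lambda n\beta,\\
\dv(2\lambda^2\nu x\,BT)&=2\lambda^2\nu B(T,b)-\lambda(\rho+2\lambda^2\nu^2)x\,\omega+2Fx\beta .
\end{align*}
The terms in $B(T,b)$ cancel. So do those in $\omega$, because $V+M=\rho x$. The terms in $\beta$ add up to $2\beta\big((1+F)x-M\big)$. Substituting $V=M-\rho c$, the remaining terms add up to
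\[
\frac\rho2\big(s(x+M)+2Hn+(3\nu^2-1)\rho c\big).
\]
Since $\rho(c-M)=\lambda^2\big(s(x+M)+2Hn\big)$, this equals $2\alpha\big((1+F)c-M\big)$. The divergence theorem finishes the proof.
\end{proof}

\section{A Willmore-type inequality}\label{sec5}

In this section the mean curvature need not be constant. We prove a more general form of Theorem \ref{Willmore}.

\begin{theorem}\label{Wgen}
Let $H>1/2$, and let $\Sigma$ be a closed immersed surface in $\HR$ whose mean curvature is at most $H$ in absolute value. If $\gamma:[0,1]\to[0,\infty)$ is continuous, convex and nondecreasing, with $\gamma(0)=0$, then
\[
\int_\Sigma|\nu|\,\gamma(|\nu|)\ \ge\ 4\pi\int_0^1\frac{t\,\gamma(t)}{\alpha(t)}\,dt .
\]
\end{theorem}

\begin{proof}
The functions $(\gamma-\gamma(\delta))_+$ satisfy the same hypotheses and increase to $\gamma$ as $\delta\to0$. So we may assume that $\gamma=0$ on $[0,\delta]$ for some $\delta\in(0,1)$. Put $\Lambda=\sqrt{1-\delta^2}/\delta$, and define the upper envelope
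\[
u(y)=\max_{p\in\Sigma}\big\{z(p)-\Lambda\dist(x(p),y)\big\},\qquad y\in\Hy .
\]
It is $\Lambda$-Lipschitz and tends to $-\infty$ at infinity. For a function $v$ on $\Hy$ we write
\[
W_v=\sqrt{1+|\nabla v|^2},\qquad \D(v)=\dv(\nabla v/W_v).
\]
We divide the proof into three parts.

\smallskip
\textbf{Part 1: $u$ is a subsolution.} We claim that there is a constant $C$ such that, near every $y\in\Hy$, some smooth function $w\le u$ satisfies
\begin{equation}\label{support}
w(y)=u(y),\qquad \nabla^2w(y)\ge-C,\qquad \D(w)(y)\ge-2H .
\end{equation}
Let $p$ realize the maximum in $u(y)$, and put $y'=x(p)$ and $d=\dist(y',y)$. For every $q\in\Sigma$,
\begin{equation}\label{cone}
z(q)-z(p)\le\Lambda\big(\dist(x(q),y)-d\big)\le\Lambda\dist(x(q),y').
\end{equation}
Hence $|\nu(p)|\ge\delta$, and near $p$ the surface is the graph of a function $v$ with $|\nabla v(y')|\le\Lambda$. We have $|\D(v)|\le2H$, and $|\nabla^2v(y')|$ is bounded in terms of $\Lambda$ and $\max_\Sigma|A|$. If $d=0$, we take $w=v$.

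Suppose that $d>0$. Use Fermi coordinates $(\xi,\zeta)$, in which the metric is $\cosh^2\zeta\,d\xi^2+d\zeta^2$, with $y'=(0,0)$ and $y=(d,0)$. The Christoffel symbols vanish along $\zeta=0$. By \eqref{cone}, the function $v-\Lambda\dist(\cdot,y)$ has a local maximum at $y'$. So at $y'$ we have
\[
v_\xi=-\Lambda,\qquad v_\zeta=0,\qquad v_{\xi\xi}\le0,\qquad W_v=1/\delta .
\]
Since $\D(v)=\delta^3v_{\xi\xi}+\delta v_{\zeta\zeta}$ there, it follows that $\delta v_{\zeta\zeta}(y')\ge-2H$. Define
\[
w(\xi,\zeta)=v(0,e^{-d}\zeta)-\Lambda\dist\big((0,e^{-d}\zeta),(\xi,\zeta)\big).
\]
By the definition of $u$, we have $w\le u$ near $y$, with equality at $y$. The formula
\[
\cosh\dist\big((0,\zeta'),(\xi,\zeta)\big)=\cosh\xi\cosh\zeta\cosh\zeta'-\sinh\zeta\sinh\zeta'
\]
shows that the distance in the definition of $w$ equals
\[
\xi+\frac{(1+e^{-2d})\cosh\xi-2e^{-d}}{\sinh\xi}\cdot\frac{\zeta^2}2+O(\zeta^4).
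\]
At $\xi=d$ the first quotient is $1-e^{-2d}$. Hence at $y$ we have $w_\xi=-\Lambda$, $w_\zeta=w_{\xi\xi}=w_{\xi\zeta}=0$, and
\[
w_{\zeta\zeta}=e^{-2d}v_{\zeta\zeta}(y')-(1-e^{-2d})\Lambda .
\]
As $\delta\Lambda<1<2H$, we get $\D(w)(y)=\delta w_{\zeta\zeta}\ge-2H$, and the Hessian bound follows too. This proves the claim.

By Lemma \ref{semiconvex},
\begin{equation}\label{weak}
\int_{\Hy}\frac{\langle\nabla u,\nabla\chi\rangle}{W_u}\le2H\int_{\Hy}\chi
\end{equation}
for every compactly supported Lipschitz function $\chi\ge0$.

We record one more consequence of the construction. Suppose that $u$ is differentiable at $y$ and $|\nabla u(y)|<\Lambda$. Since $\nabla w(y)=\nabla u(y)$, the case $d>0$ cannot occur. Therefore
\begin{equation}\label{contact}
x^{-1}(y)\ne\emptyset,\quad\text{and}\quad |\nu|=1/W_u(y)\ \text{ at every highest point of }x^{-1}(y).
\end{equation}

\smallskip
\textbf{Part 2: the level sets of $u$.} Put $\mu=1/W_u$ and $\eta=|\nabla u|/W_u$, so that $\mu^2+\eta^2=1$. Let $\mathcal A(\tau)$ be the area of $\{u>\tau\}$. Apply \eqref{weak} to $\chi=\min\{(u-\tau)_+/\varepsilon,1\}$, use the coarea formula and let $\varepsilon\to0$. For almost every $\tau$ we obtain
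\[
\int_{\{u=\tau\}}\eta\,d\mathcal H^1\le2H\mathcal A(\tau).
\]
The isoperimetric inequality in $\Hy$ (see \cite{Os}) gives
\[
\mathcal H^1(\{u=\tau\})^2\ge4\pi\mathcal A(\tau)+\mathcal A(\tau)^2 .
\]
For $\sigma\ge0$ define
\[
\eta_*(\sigma)=\min\Big\{1,\,2H\sqrt{\frac{\sigma}{4\pi+\sigma}}\Big\},\qquad \mu_*(\sigma)=\sqrt{1-\eta_*(\sigma)^2}.
\]
Fix a generic $\tau<\max u$, and evaluate $\eta_*$ and $\mu_*$ at $\mathcal A(\tau)>0$. The last two inequalities, together with $\eta\le1$, yield
\begin{equation}\label{mean}
\int_{\{u=\tau\}}(\eta_*-\eta)\,d\mathcal H^1\ge0 .
\end{equation}
We claim that
\begin{equation}\label{level}
\int_{\{u=\tau\}}\frac{\gamma(\mu)-\gamma(\mu_*)}{|\nabla u|}\,d\mathcal H^1\ge0 .
\end{equation}
This is clear if $\mu_*=0$. Otherwise, where $\mu\ne\mu_*$, the integrand equals $(\eta_*-\eta)\Theta(\mu)$, with
\[
\Theta(\mu)=\frac{\gamma(\mu)-\gamma(\mu_*)}{\mu-\mu_*}\cdot\frac{\mu}{\mu+\mu_*}\cdot\Big(1+\frac{\eta_*}{\sqrt{1-\mu^2}}\Big).
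\]
Each of the three factors is nonnegative and nondecreasing in $\mu$, and $\eta_*-\eta$ has the sign of $\mu-\mu_*$. So the integrand is at least $\Theta_*(\eta_*-\eta)$, where $\Theta_*\ge0$ is the left limit of $\Theta$ at $\mu_*$. Now \eqref{level} follows from \eqref{mean}.

The functions $\gamma(\mu)$ and $\gamma(\mu_*(\mathcal A(u)))$ are bounded and vanish outside a compact set; for the first one this follows from \eqref{contact}. Integrate \eqref{level} in $\tau$ by the coarea formula. On the set $\{\nabla u=0\}$ we have $\gamma(\mu)=\gamma(1)\ge\gamma(\mu_*)$. Hence
\[
\int_{\Hy}\gamma(\mu)\ \ge\ \int_{\Hy}\gamma\big(\mu_*(\mathcal A(u))\big)\ \ge\ \int_0^\infty\gamma(\mu_*(\sigma))\,d\sigma .
\]
The second inequality holds because $\gamma\circ\mu_*$ is nonincreasing and the set $\{\mathcal A(u)\le\sigma\}$ has area at least $\sigma$. The substitution $t=\mu_*(\sigma)$ gives $\sigma=4\pi(1/\rho(t)-1)$ and $d\sigma=-2\pi t\,dt/\alpha(t)$. Thus
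\begin{equation}\label{top}
\int_{\Hy}\gamma(1/W_u)\ \ge\ 2\pi\int_0^1\frac{t\,\gamma(t)}{\alpha(t)}\,dt .
\end{equation}

\smallskip
\textbf{Part 3: return to $\Sigma$.} Define $\tilde u$ in the same way with $-z$ in place of $z$. It also satisfies \eqref{top}, and it satisfies \eqref{contact} with lowest points in place of highest points.

Let $y$ be a regular value of $x:\Sigma\to\Hy$ at which $u$ and $\tilde u$ are differentiable. The fiber $x^{-1}(y)$ has an even number of points, since $x$ has degree zero. If the fiber is not empty, it therefore contains two distinct points, one highest and one lowest. Recall that $\gamma(1/W_u)>0$ implies $|\nabla u|<\Lambda$, and likewise for $\tilde u$. So \eqref{contact} gives
\[
\sum_{p\in x^{-1}(y)}\gamma(|\nu(p)|)\ \ge\ \gamma\big(1/W_u(y)\big)+\gamma\big(1/W_{\tilde u}(y)\big).
\]
The Jacobian of $x$ is $|\nu|$. The area formula and \eqref{top} complete the proof.
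\end{proof}

\begin{proof}[Proof of Theorem \ref{Willmore}]
The polynomial $\gamma(t)=t\,\alpha(t)$ has nonnegative coefficients, so Theorem \ref{Wgen} applies to it and gives
\begin{equation}\label{W}
3\int_\Sigma\nu^2\alpha\ \ge\ 4\pi .
\end{equation}
This is the stated inequality. By \eqref{SHarea}, equality holds for $S_H$.
\end{proof}

\section{Proof of the main theorem}\label{sec6}

Let $\Sigma$ be a closed CMC surface of genus $g$ and index at most one. Let $\varphi>0$ be the first eigenfunction of $L$. Then
\begin{equation}\label{index}
Q(f)\ge0\qquad\text{for every }f\in W^{1,2}(\Sigma)\text{ with }\int_\Sigma f\varphi=0 .
\end{equation}

We first choose the axis. Since $M$ is future timelike everywhere, so is the vector $\int_\Sigma\varphi M$. It is therefore a positive multiple of a point $o\in\Hy$, which we now fix. Let $e_1,e_2$ be an orthonormal basis of $o^\perp$ and put $M_i=\langle M,e_i\rangle$. Then $\int_\Sigma\varphi M_i=0$, so $Q(M_i)\ge0$ for $i=1,2$. By Proposition \ref{LM} and \eqref{inner},
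\[
-M_0LM_0+M_1LM_1+M_2LM_2=\langle M,LM\rangle=-2(\alpha+\beta).
\]
Integration gives
\begin{equation}\label{I}
\int_\Sigma M_0LM_0\ \le\ 2\int_\Sigma(\alpha+\beta).
\end{equation}

The next estimate combines \eqref{I} with Hersch's argument. The potential $|A|^2-s$ of $L$ has no sign in general, so we weight the meromorphic map by a function of $M_0$.

\begin{proposition}\label{upper}
If $\Sigma$ admits a holomorphic map onto $\mathbb S^2$ of degree $k\ge1$, then
\[
\int_\Sigma\alpha\ \le\ 2\pi(k+1-g).
\]
\end{proposition}
\begin{proof}
Define a $C^1$ function on $(0,\infty)$ by
\[
\psi(t)=\begin{cases}2-t,&0<t\le1,\\ 1/t,&t\ge1.\end{cases}
\]
Checking the two intervals separately, we find
\begin{equation}\label{psi}
0<t\psi\le1,\qquad 2t^2\psi'^2\le1+\psi^2,\qquad (1+\psi^2)(1+t^2)\ge(t+\psi)^2\ge4 .
\end{equation}
Below, $\psi$ and $\psi'$ are evaluated at $M_0>0$. Put $f=M_0\psi$, so that $0<f\le1$.

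By Lemma \ref{Hersch}, there is a holomorphic map $\phi=(\phi_1,\phi_2,\phi_3):\Sigma\to\mathbb S^2$ of degree $k$ with $\int_\Sigma\varphi f\phi=0$. It satisfies $|\phi|=1$ and $\int_\Sigma|\nabla\phi|^2=8\pi k$. By \eqref{index},
\[
0\le\sum_{j=1}^3Q(f\phi_j)=Q(f)+\int_\Sigma f^2|\nabla\phi|^2\le Q(f)+8\pi k .
\]
Integration by parts gives
\[
-Q(f)=\int_\Sigma\psi^2M_0LM_0-M_0^2\psi'^2|\nabla M_0|^2 .
\]
Adding \eqref{I}, we obtain
\[
\int_\Sigma(1+\psi^2)M_0LM_0-M_0^2\psi'^2|\nabla M_0|^2\ \le\ 8\pi k+2\int_\Sigma(\alpha+\beta).
\]
By \eqref{key} and \eqref{psi}, the integrand on the left is at least
\[
(1+\psi^2)(1+M_0^2)(\alpha+\beta)+\Big(\frac{1+\psi^2}2-M_0^2\psi'^2\Big)|\nabla M_0|^2\ \ge\ 4(\alpha+\beta).
\]
Hence $\int_\Sigma(\alpha+\beta)\le4\pi k$. Adding the first identity of Proposition \ref{GB} proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the Riemann--Roch theorem, $\Sigma$ has a non-constant meromorphic function of degree $k\le g+1$. Proposition \ref{upper} and \eqref{W} then give
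\[
\int_\Sigma\alpha\ \le\ 4\pi\ \le\ 3\int_\Sigma\nu^2\alpha .
\]
With $F=\lambda^2(3\nu^2-1)$ as before, the second identity of Proposition \ref{GB} yields
\begin{equation}\label{Fpos}
\int_\Sigma F(\alpha+\beta)=2\int_\Sigma F\alpha\ \ge\ 0 .
\end{equation}

Since $LM_0=2\alpha c_0+2\beta x_0$, inequality \eqref{I} can be written as
\[
\int_\Sigma\alpha(M_0c_0-1)+\beta(M_0x_0-1)\ \le\ 0 .
\]
We add to it the component along $o$ of the identity in Proposition \ref{Mink}. For every real $t$,
\[
M_0t-1+(1+F)t-M_0=(t-1)(M_0+1+F)+F .
\]
Using this with $t=c_0$ and $t=x_0$, we arrive at
\[
\int_\Sigma\big(\alpha(c_0-1)+\beta(x_0-1)\big)(M_0+1+F)+\int_\Sigma F(\alpha+\beta)\ \le\ 0 .
\]
Here $c_0\ge1$, $x_0\ge1$, $\alpha>0$ and $M_0+1+F>1-\lambda^2>0$. In view of \eqref{Fpos}, the first integrand must vanish identically. Thus
\[
c\equiv o,\qquad \beta\,(x_0-1)\equiv0 .
\]

By the definition of $c$, the vectors $o$, $x$ and $n$ are linearly dependent at every point. So the Jacobi field $\Phi_o=\det(o,x,n)$ vanishes identically, and the surface is invariant under the rotations about $\{o\}\times\R$.

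It remains to identify the surface. Let $r=\dist(x,o)$. By \eqref{inner} we have $\cosh r=(1+\lambda^2s)/\rho$, that is,
\[
\tanh\frac r2=\lambda\sqrt{1-\nu^2}.
\]
No open subset of $\Sigma$ is mapped into the axis, so $x_0>1$ on a dense set. Hence $B\equiv0$. Then \eqref{AB} gives $\nabla\nu=-H\rho\nabla z$, so $z+h(\nu)$ is constant. Comparing with \eqref{SH}, we see that $X(\Sigma)\subset S_H$ after a vertical translation. The map $X:\Sigma\to S_H$ is a local diffeomorphism from a closed connected surface to a sphere. It is therefore a covering map, and hence a diffeomorphism.
\end{proof}

\section{Further discussion on quotients}\label{sec7}

Theorem \ref{main} fails in the quotients $\Hy\times(\R/l\mathbb Z)$. Indeed, the vertical torus over a circle of geodesic curvature $2H$ has $L=\Delta+4H^2-1$, and its index is one when $l\le2\pi/\sqrt{4H^2-1}$. This torus has $\nu\equiv0$, so it is Theorem \ref{Willmore} that breaks down.

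On the other hand, Sections \ref{sec2} and \ref{sec4} and the proof of Proposition \ref{upper} involve the height only through the vector field $T$. They remain valid in the quotient and give the following bound.

\begin{proposition}
A closed immersed CMC surface of Morse index at most one in $\Hy\times(\R/l\mathbb Z)$ has genus at most three.
\end{proposition}
\begin{proof}
Every closed Riemann surface of genus $g$ has a non-constant meromorphic function of degree $k\le(g+3)/2$; see \cite{GH}. Since $\alpha>0$, Proposition \ref{upper} gives $k\ge g$. Hence $g\le3$.
\end{proof}

\begin{remark}
The proof of Theorem \ref{Wgen} uses the product structure, through the fact that the horizontal part of the normal is perpendicular to the level curves of the height. We make no claim about the twisted space $\widetilde{\mathrm{SL}}_2(\R)$, nor about complete non-compact stable surfaces.
\end{remark}

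\appendix
\section{Two analytic tools}\label{secA}

The first tool is Hersch's lemma, in the form used by Yang and Yau.

\begin{lemma}[\cite{Hersch,YY}]\label{Hersch}
Let $\phi:\Sigma\to\mathbb S^2\subset\R^3$ be a non-constant holomorphic map on a closed Riemannian surface, and let $\theta$ be a positive continuous function on $\Sigma$. Then there is an orientation-preserving M\"obius transformation $\Gamma$ of $\mathbb S^2$ such that $\int_\Sigma\theta\,(\Gamma\circ\phi)=0$.
\end{lemma}

The second tool passes from support functions to weak subsolutions. The argument is well known (compare \cite{JJ}), and we include it for the operator $\D$.

\begin{lemma}\label{semiconvex}
Let $u$ be a Lipschitz function on $\Hy$ and let $C$ be a constant. Suppose that near every point $y$ there is a smooth function $w\le u$ satisfying \eqref{support}. Then \eqref{weak} holds for every compactly supported Lipschitz function $\chi\ge0$.
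\end{lemma}
\begin{proof}
By a partition of unity, we may assume that $\chi$ is supported in a relatively compact coordinate ball. The gradients $\nabla w(y)$ are bounded by the Lipschitz constant of $u$. So the coordinate Hessians of the support functions at their contact points are uniformly bounded below.

Let $\hat u$ be the sum of $u$ and a large multiple of the squared coordinate norm. At every point, $\hat u$ has a lower support function with positive definite Hessian. Hence the difference of $\hat u$ and an affine function has no interior maximum on any segment, and so $\hat u$ is convex.

By Alexandrov's theorem \cite{EG}, $u$ is twice differentiable almost everywhere. At such a point $\nabla u=\nabla w$ and $\nabla^2u\ge\nabla^2w$, so $\D(u)\ge-2H$ there.

Let $u_j$ be the mollifications of $u$ in these coordinates. Their gradients are uniformly bounded and their Hessians are uniformly bounded below. Both converge almost everywhere to those of $u$. Thus the functions $\D(u_j)$ are uniformly bounded below and converge almost everywhere to $\D(u)$. By dominated convergence and Fatou's lemma,
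\[
-\int_{\Hy}\frac{\langle\nabla u,\nabla\chi\rangle}{W_u}=\lim_{j\to\infty}\int_{\Hy}\chi\,\D(u_j)\ \ge\ -2H\int_{\Hy}\chi .\qedhere
\]
\end{proof}

\end{document}
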